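# The $(h,k)$-server problem: Every metric is almost as easy as paging

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the $(h,k)$-server problem, an online algorithm with $k$ servers competes against an offline optimum with $h\le k$ servers. Sleator and Tarjan showed in 1985 that the deterministic competitive ratio on uniform metrics is $k/(k-h+1)$. Manasse, McGeoch and Sleator asked whether additional servers are similarly helpful on other metrics. The best published bound for general metrics is $h$, which is obtained by leaving the additional servers idle.

We show that the paging bound holds on *every* metric space and for *all* $k\ge h$, up to a factor $h^{o(1)}$. Thus, for every $c\in[0,1]$, adding $h^c$ servers lowers the ratio to $h^{1-c+o(1)}$, and this exponent is optimal. The proof rounds the recent polylogarithmic randomized $h$-server algorithm deterministically. It rests on a lazy adversary potential that resembles one of Coester and Koutsoupias.

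## 1 Introduction

In the $k$-server problem [MMS88], requests appear one at a time at points of a metric space, and each must be covered at once by one of $k$ servers. The cost is the total movement. The $(h,k)$-server problem compares this cost to the offline optimum with only $h\le k$ servers, and so measures how far spare servers can replace knowledge of the future.

For paging, which is the case of a uniform metric, the optimal deterministic ratio is exactly $k/(k-h+1)$ [ST85]. The question whether this tradeoff extends to other metrics is as old as the $k$-server problem; see [BBCJ20] for its history. It does not extend exactly. Bar-Noy and Schieber showed that the ratio on the line stays at $2$ for $h=2$ and all $k$ [BE98, p. 175]. Bienkowski, Byrka, Coester and Jeż [BBCJ20] proved a lower bound of $\Omega(\log\log h)$ for arbitrarily large $k$, so some loss growing with $h$ is unavoidable.

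The following deterministic upper bounds are known:

- $k/(k-h+1)$ on weighted stars [You94];
- $O(d(2d/\epsilon)^{d+1})$ on trees of depth $d$, for $k=(1+\epsilon)h$ and $0<\epsilon\le1$ [BEJK19];
- $2h$ on all metrics for the work function algorithm, which need not know $h$ [Kou99];
- $h$ on all metrics, by the recent proof of the $k$-server conjecture [CKZ26].

The last two bounds do not improve as $k$ grows. For $k=h+\sqrt h$, for instance, they leave the ratio anywhere between about $\sqrt h$ and $h$. The classical algorithms cannot close this gap, since both Double Coverage and the work function algorithm have ratio $\Omega(h)$ even for $k=2h$ [BEJK19].

### 1.1 Our contribution

We determine the entire tradeoff up to a subpolynomial factor.

**Theorem 1.** *For all $k\ge h\ge2$ and every metric space, there is a deterministic algorithm for the $(h,k)$-server problem with competitive ratio*
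$$\frac{k}{k-h+1}\cdot 2^{O(\log^{3/4}h)}.$$

This follows by applying the next theorem to the $O(\log^2h)$-competitive randomized algorithm of the recent preprint [Ope26]. Theorem 2 itself does not depend on that preprint.

**Theorem 2.** *Let $k\ge h\ge2$. If a metric space admits a randomized $h$-server algorithm that is $\rho$-competitive against oblivious adversaries, then it admits a deterministic $(h,k)$-server algorithm with ratio $\rho\cdot\frac{k}{k-h+1}\cdot2^{O(\log^{3/4}h)}$.*

We round the fractional solution given by the expected server positions. The proof has three parts.

**(a)** A fractional solution whose atoms are all large can be rounded with few spare servers per unit of mass. Here our argument resembles the scheme of Coester and Koutsoupias [CK21]. Their potential is a minimum over ordered witnesses and describes an adversary who stays put and insists on its points in order of priority. Competitiveness then reduces to a static exchange argument, which shows that some minimizer gives the last request top priority. Our adversary is the fractional solution, and our witnesses are transport plans with ranked demands.

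**(b)** Every fractional solution can be concentrated online on $h^{1+o(1)}$ moving points, at a subpolynomial loss.

**(c)** The number of moving points that carry fractional mass can be divided by about $\beta$ while the cost is multiplied by about $\beta$. Iterating this exchange gives the linear dependence on $k/(k-h+1)$.

Several ingredients have precedents. Matching potentials are classical [CDRS93]. Cosson and Massoulié [CM24] discretize fractional strategies by minimizing movement plus a transport potential; see also [CC26]. Rounding along the forest of an extreme point is familiar from [LST90], and rounding subtree masses from [BBMN15]. Separated heavy balls appear in [MP03] and, for servers, in [Ope26]. Swapping a tree edge for one of less than half its weight goes back to [IW91].

### 1.2 Overview

Section 2 introduces the rounding problem. Section 3 defines the potential and proves part (a). Parts (b) and (c) are proved in Sections 4 and 5, and Section 6 combines them.

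## 2 Preliminaries

**Basic notation.** The metric space is $(M,d)$, and $B(y,R)$ is the closed ball of radius $R$ around $y$. We write $\log$ for the binary logarithm. All measures on $M$ have finite support and are nonnegative unless called signed. We write $|\nu|$ for the (signed) total mass of $\nu$ and $\delta_p$ for a unit mass at $p$. A *configuration* is an integer-valued measure.

For a signed measure $\sigma$ with $|\sigma|=0$, let $\|\sigma\|$ be the minimum cost of transporting its negative part to its positive part. This is a norm, and $\|\nu'-\nu\|$ is the cost of moving from $\nu$ to $\nu'$. The *cost* of a sequence $(\nu_t)$ of constant mass is $\sum_t\|\nu_t-\nu_{t-1}\|$.

**Competitiveness.** An algorithm is $\rho$-competitive if its cost is at most $\rho\cdot\mathrm{OPT}_h$ plus a constant independent of the request sequence. We may therefore begin by moving everything to one point $o$. All sequences of measures below are concentrated at $o$ at time $0$.

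We use two known results.

- The work function algorithm with $h$ servers is $(2h-1)$-competitive on every metric space [KP95].
- There is an absolute constant $c$ such that, for every $h\ge2$, every metric space with more than $h$ points and every initial configuration, some randomized $h$-server algorithm is $c\log^2(h+1)$-competitive against oblivious adversaries [Ope26].

Spaces with at most $h$ points are trivial, so Theorem 2 implies Theorem 1.

**Fractional solutions.** We may assume that a randomized algorithm moves servers only to requested points. Its expected configuration $x_t$ after request $r_t$ then has finite support and is determined by $r_1,\dots,r_t$. It has mass $h$ and satisfies $x_t(r_t)\ge1$. By convexity of the norm, the cost of $(x_t)$ is at most the expected cost of the algorithm.

### 2.1 Ledgers and guides

To allow recursion, we consider fractional solutions that can gain and lose whole servers for free.

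A *ledger* is a sequence of measures $\nu_t$ of integer mass, together with integer-valued signed measures $E_t$ such that $|\nu_t|=|\nu_{t-1}|+|E_t|$. Its *flow* is
$$F=\sum_t\|\nu_t-\nu_{t-1}-E_t\|.$$
An online algorithm *serves* the ledger with $s$ spare servers if it chooses configurations $Y_t$ with $|Y_t|=|\nu_t|+s$ and $Y_t\ge\lfloor\nu_t\rfloor$ pointwise. It pays $\sum_t\|Y_t-Y_{t-1}-E_t\|$.

A *guide* of size $n\in\mathbb N$ is a sequence of measures $\mu_t$ of mass $n$, revealed together with the ledger. Every atom of $\mu_t$ must have mass at least $1$, and $\nu_t$ and $E_t$ must be supported on $\operatorname{supp}\mu_t$. We denote the cost of the guide by $S$. It is a *$\beta$-guide* if, in addition, each $\mu_t$ is a configuration and $\nu_t\le2\beta\mu_t$.

## 3 The potential

**Theorem 3.** *A ledger with a guide of size $n$ can be served with at most $qn$ spare servers at cost at most $q(F+S)$, where $q=2^{O(\sqrt{\log 2n})}$. Moreover, $Y_t\ge\nu_t$ for all $t$.*

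### 3.1 A lazy adversary with ranked demands

Let
$$b=\big\lceil2^{\sqrt{\log 2n}}\big\rceil,\qquad J=2\big\lceil\sqrt{\log 2n}\,\big\rceil,\qquad D=2(J+2)b.$$
Consider measures $\mu,\nu$ with $|\mu|=n$, and a configuration $Y$ with $|Y|=|\nu|+(J+1)Dn$. For each point $w$ and each *rank* $j\in\{0,\dots,J+1\}$ there is a *node* $(w,j)$. Its demand is $D\mu(w)$ if $j\le J$, and $\nu(w)$ if $j=J+1$. A *plan* $f$ ships $Y(y)$ divisible units from each point $y$ so as to meet all demands. Define
$$\Phi(\mu,\nu,Y):=\min_f\sum_{y,w,j}3^j\,d(y,w)\,f(y,(w,j)).$$

This is the algorithm's debt to an adversary who never moves again and collects its demands, charging more for higher ranks. Only the top rank represents real demand. The lower ranks provide material for exchanges.

Composing a plan with optimal transports of the demands gives, for $|\mu'|=|\mu|$ and $|\nu'|=|\nu|$,
$$\Phi(\mu',\nu',Y)\le\Phi(\mu,\nu,Y)+3^{J+1}\big(\|\nu'-\nu\|+D\|\mu'-\mu\|\big).\tag{1}$$

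A shipment from $y$ to $(w,j)$ is *remote* if $y\ne w$. We call $Y$ *stable* if
$$\Phi(\mu,\nu,Y)\le\Phi(\mu,\nu,Y-\delta_y+\delta_w)+d(y,w)$$
for all $y\in\operatorname{supp}Y$ and $w\in\operatorname{supp}\mu$. The theorem reduces to the following static statement.

**Lemma 4.** *Suppose that all atoms of $\mu$ have mass at least $1$, that $\operatorname{supp}\nu\subseteq\operatorname{supp}\mu$, and that $Y$ is stable. Then some optimal plan has no remote shipment of rank $J+1$.*

*Proof of Theorem 3.* Write $E_t=E^+-E^-$ for the decomposition into positive and negative parts, and let $\bar\nu=\nu_t+E^-$ and $Y'=Y_{t-1}+E^+$. Among the finitely many configurations of mass $|Y'|$ on $\operatorname{supp}Y'\cup\operatorname{supp}\mu_t$, choose $Y$ to minimize
$$\|Y-Y'\|+\Phi(\mu_t,\bar\nu,Y).$$
By the triangle inequality $Y$ is stable, so $Y\ge\bar\nu$ by Lemma 4. Set $Y_t=Y-E^-\ge\nu_t$. The algorithm pays $\|Y-Y'\|$.

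Deleting shipments of length zero from the plan of Lemma 4 gives $\Phi(\mu_t,\nu_t,Y_t)\le\Phi(\mu_t,\bar\nu,Y)$. Adding such shipments gives $\Phi(\mu_{t-1},\nu_{t-1}+E^+,Y')\le\Phi(\mu_{t-1},\nu_{t-1},Y_{t-1})$. By the choice of $Y$ and (1),
$$\begin{aligned}\|Y-Y'\|+\Phi(\mu_t,\nu_t,Y_t)&\le\Phi(\mu_t,\bar\nu,Y')\\&\le\Phi(\mu_{t-1},\nu_{t-1},Y_{t-1})+3^{J+1}\big(\|\nu_t-\nu_{t-1}-E_t\|+D\|\mu_t-\mu_{t-1}\|\big).\end{aligned}$$
The potential is nonnegative and initially zero. Summing over $t$ proves the theorem with $q=3^{J+1}D$. ∎

### 3.2 The exchange argument

We now prove Lemma 4. Let $f$ be an optimal extreme point of the transportation polytope. Its positive entries form a forest in the bipartite graph between $\operatorname{supp}Y$ and the nodes. For $j\le J$, let
$$U_j=\{w\in\operatorname{supp}\mu: f(w,(w,j))=0\}.$$
We first observe:
$$\text{if $(w,j)$ receives a remote shipment, then $w\in U_i$ for all $i<j$.}\tag{2}$$
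Otherwise we could exchange part of this shipment with part of the shipment from $w$ to $(w,i)$, which lowers the cost. It therefore suffices to prove $U_J=\emptyset$.

Fix $2\le j\le J$ and $w\in U_j$, and let $v=(w,j)$. A *supplier* of $w$ is a point $y$ with $f(y,v)>0$; necessarily $y\ne w$. A supplier is *loose* if it ships at least one unit in total to $v$ and to nodes of rank below $j$. Otherwise it is *tight*.

**Claim 5.** *The point $w$ has at least $D$ tight suppliers.*

*Proof.* The demand of $v$ is at least $D$, and each tight supplier contributes less than $1$. So it suffices to show that the loose suppliers together contribute less than $1$.

Suppose not, and let $y$ be a loose supplier nearest to $w$. Choose amounts $0\le g(y')\le f(y',v)$ over the loose suppliers, with sum $1$ and with $g(y)=\min\{1,f(y,v)\}$. Let
$$\Delta=\sum_{y'}g(y')\,d(y',w)\ge d(y,w)>0.$$
Since $y$ is loose, we can also select $1-g(y)$ units of its shipments of rank below $j$.

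Move one server from $y$ to $w$ and let it replace the shipments $g$. This saves $3^j\Delta$. Each loose $y'\ne y$ now has $g(y')$ free units, and these take over the selected shipments of $y$. Since $d(y',y)\le2d(y',w)$, this adds at most $2\cdot3^{j-1}\Delta$. Hence $\Phi$ drops by at least $3^{j-1}\Delta>d(y,w)$, contradicting stability. ∎

*Proof of Lemma 4.* Let $y$ be a tight supplier of $w\in U_j$. As $Y(y)\ge1$, it also ships to a node $(w',j')\ne(w,j)$ with $j'\ge j$. We claim that $w'\in U_{j-2}$. If $w'\ne y$, this follows from (2). If $w'=y$ and $y\notin U_{j-2}$, then by (2) the whole demand of $(y,j-1)$ comes from $y$. This would make $y$ loose, so the claim holds. By (2), also $w\in U_{j-2}$.

Consider the subforest induced by the tight suppliers of all $w\in U_j$ and the nodes in $U_{j-2}\times\{0,\dots,J+1\}$. Let $e$ be its number of edges. Each of these suppliers has degree at least $2$ in it, so
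$$e\le e/2+(J+2)|U_{j-2}|.$$
Claim 5 gives $e\ge D|U_j|$, and therefore $|U_{j-2}|\ge b|U_j|$. If $U_J\ne\emptyset$, then $|U_0|\ge b^{J/2}>n$. But $\mu$ has at most $n$ atoms. ∎

## 4 Concentrating a fractional solution

A fractional solution may have arbitrarily many tiny atoms. In this section we replace it by one that has a guide.

A *particle system* of integer mass $h$ is a sequence of step functions $X_t\colon[0,h)\to M$ with $X_0\equiv o$. Its cost is $\sum_t\int d(X_{t-1}(a),X_t(a))\,da$. Its *distribution* $x_t$ is the image of Lebesgue measure under $X_t$. At some times there is a *request*, which is a set $A_t$ of measure $1$ on which $X_t$ has a constant value $r_t$. All sets of particles are finite unions of intervals.

**Theorem 6.** *There is a nondecreasing function $Q(h)=2^{O(\sqrt{\log 2h})}$ with the following property. Given a particle system of mass $h$ and cost $C$, one can maintain online a particle system $Z_t$ of* shadows *and configurations $G_t$ of a fixed mass at most $Q(h)h$ such that:*

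1. *$Z_t=r_t$ on $A_t$, and every shadow is at $o$ or at a point requested so far;*
2. *the distribution of $Z_t$ is pointwise at most $G_t$;*
3. *$(Z_t)$ and $(G_t)$ each have cost at most $Q(h)C$;*
4. *particles that have had the same positions and belonged to the same requests have the same shadow.*

The proof has three steps. We assign the particles to hubs, bound the total scale at which hubs disappear, and then bound the cost of reassigning particles.

### Step 1: Hubs

Let $b=\lceil2^{\sqrt{\log 2h}}\rceil$, and let $L$ be maximal with $b^L\le h$. Take $L+2$ copies of each particle, indexed by $0,\dots,L$ and $*$.

A *hub* has a level $i\in\{0,\dots,L\}$, a fixed location $y$ and a fixed radius $R_y$. We denote the hub by $y$ as well. Its *gap* $\gamma_y$ is the current distance to the nearest other hub of its level, or $\infty$ if there is none.

Every copy of a particle is a *member* of one hub, and its *leash* is its distance from that hub. The shadow of a particle is the location of the hub of its $*$-copy. Some members of each hub form its *core*. At the end of each time step, every hub $y$ of level $i$ will satisfy:

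- **(I1)** $\gamma_y>12R_y$;
- **(I2)** $x_t(B(y,\gamma_y/6))\ge b^i/2$;
- **(I3)** the core has mass $1/2$, consists of $i$-copies, and lies in $B(y,\gamma_y/3)$.

Note that the balls $B(y,\gamma_y/3)$ of one level are pairwise disjoint. Initially there is a single hub at $o$, with level $L$, radius $0$ and a core as in (I3).

Hubs are created by a procedure $\mathrm{Open}(i,y,R)$, which is called only when $x_t(B(y,R))\ge b^i$. A level-$i$ hub $z$ *conflicts* with the call if $d(y,z)\le12\max\{R,R_z\}$.

- If some conflicting hub has $R_z\le2R$, the procedure returns it.
- Otherwise it creates and returns a hub at $y$ with radius $R$ and empty core. This hub *absorbs* all conflicting hubs: they are deleted, and their members become its non-core members.

In both cases (I1) is preserved, and the returned hub has radius at most $2R$ and lies within $24R$ of $y$.

Let $m_i=(L+2)b^{i+1}$. After the particles have moved at time $t$, we run three phases.

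**Request.** If there is a request, transfer the $*$-copies of $A_t$ to the hub $\mathrm{Open}(0,r_t,0)$.

**Expiry.** For $i=0,\dots,L$ in this order, as long as some level-$i$ hub $y$ violates (I2), let it *expire* as follows.

- If its members have mass greater than $2m_i$, let $R$ be minimal such that those with leash at most $R$ have mass at least $m_i$. Then $x_t(B(y,R))\ge b^{i+1}$, which also shows $i<L$. *Promote* all members with leash at least $R$ by transferring them to $\mathrm{Open}(i+1,y,R)$. Their mass exceeds $m_i$.
- Transfer the remaining members, which have mass at most $2m_i$, to a nearest other hub of level $i$. Such a hub exists because (I2) holds when $\gamma_y=\infty$. Delete $y$.

All transferred members become non-core members.

**Repair.** First remove from each core the members outside $B(y,\gamma_y/3)$; they remain members of $y$. Then fill each core up to mass $1/2$ with $i$-copies, transferring them to $y$. They are taken from $B(y,R_y)$ if the hub was created in this time step, and from $B(y,\gamma_y/6)$ otherwise. These balls contain enough $i$-copies, and by disjointness none of them belongs to another core.

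The invariants now hold. The hub returned in the request phase is at $r_t$ and survives the time step, because $x_t(r_t)\ge1$. This gives property 1. Property 4 holds because $*$-copies never enter a core, so their transfers depend only on their hub, their position and the requests.

### Step 2: Expiries are paid by movement

**Lemma 7.** *The gaps of the level-$i$ hubs at the moments of their expiry sum to $O(\log^2 2h)\cdot C/b^i$.*

*Proof.* Let $\theta=b^i$ and $\alpha=\ln 4h$. For a hub $y$ that expires with gap $s_y$, define
$$\psi_y(p)=\exp\Big(-\alpha\max\Big\{0,\frac{12\,d(y,p)}{s_y}-1\Big\}\Big),\qquad V_y(t)=\int\psi_y\,dx_t.$$
By (I1) we have $R_y<s_y/12$, so $V_y\ge\theta$ when $y$ is created. When it expires, $V_y\le\theta/2+he^{-\alpha}\le3\theta/4$.

For all $V,V'\ge0$ and all points $p,p'$,
$$\min\{V,\theta\}-\min\{V',\theta\}\le\frac{\theta\max\{0,V-V'\}}{\max\{V,\theta\}},\qquad \psi_y(p)-\psi_y(p')\le\frac{12\alpha}{s_y}\,\psi_y(p)\,d(p,p').$$
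Sum over the time steps $t$ after the creation of $y$, up to and including its expiry. This gives
$$s_y\le48\alpha\sum_t\int\frac{\psi_y(X_{t-1}(a))}{\max\{V_y(t-1),\theta\}}\,d(X_{t-1}(a),X_t(a))\,da.$$
It remains to prove that, for every time $t$ and point $p$,
$$\sum_y\frac{\psi_y(p)}{\max\{V_y(t-1),\theta\}}=O(\alpha/\theta).\tag{3}$$
Here $y$ ranges over the level-$i$ hubs that exist at the end of step $t-1$ and expire later.

By (I2) there are at most $2h$ such hubs. Those with $d(y,p)>s_y/6$ have $\psi_y(p)\le1/(4h)$, so together they contribute at most $1/(2\theta)$.

List the others as $y_1,y_2,\dots$ in order of expiry, and write $s_u$ for $s_{y_u}$. For $u<v$, the hub $y_v$ still exists when $y_u$ expires. Hence
$$s_u\le d(y_u,y_v)\le(s_u+s_v)/6,\qquad\text{so}\qquad s_v\ge5s_u.$$
For $u\ge2$, the gap of $y_u$ at the end of step $t-1$ is at most $d(y_{u-1},y_u)\le s_u/5$. Its ball in (I2) therefore lies within distance $s_u$ of $p$.

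Let $c=\lceil\log_5(12\alpha)\rceil$. If $2\le u\le v-c$, then $\psi_{y_v}\ge\psi_{y_v}(p)/e$ on this ball. The balls are disjoint and have mass at least $\theta/2$ each, so
$$V_{y_v}(t-1)\ge(v-c-1)\,\frac{\theta}{2e}\,\psi_{y_v}(p).$$
Thus $y_v$ contributes at most $2e/((v-c-1)\theta)$ if $v>c+1$, and at most $1/\theta$ in any case. Summing over $v\le2h$ proves (3). ∎

### Step 3: The cost of transfers

A transfer costs its mass times the distance between the two hubs.

**Lemma 8.** *All transfers together cost $O\big((L+2)\,b\,1000^L\log^2 2h\big)\cdot C$.*

*Proof.* Let $\pi_i=1000^{L-i}$. The *weight* of a member of a level-$i$ hub $y$ is its leash plus $48R_y$. Its *price* is $28\pi_i$ if it is in the core, and $\pi_i$ otherwise. Let $\Psi$ be the integral of price times weight over all copies.

Initially $\Psi=0$, and particle movement increases it by at most $28\pi_0(L+2)C$ in total. For each operation we bound the amortized cost, meaning transfer cost plus change of $\Psi$.

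*Request.* The new weight is zero, and the old leash pays for the transfer.

*Absorption of $z$.* A member moves by at most $12R_z$, and the radius of its hub drops by at least $R_z/2$. Its weight therefore drops by at least $12R_z$. Its price does not increase and is at least $1$, so the amortized cost is at most zero.

*Promotion.* A member with leash $\ell\ge R$ moves by at most $24\ell$. Its new weight is at most $\ell+24R+96R\le121\ell$. The amortized cost per unit is at most
$$(145\pi_{i+1}-\pi_i)\ell\le-855\pi_{i+1}R,$$
and at least one unit is promoted.

*The first core of a hub.* Transferring a particle costs at most its old leash plus its new leash, and its old potential pays for the former. For a hub of level $i+1$ and radius $R$, the amortized cost is thus at most $\frac12(R+28\pi_{i+1}\cdot49R)\le687\pi_{i+1}R$. This is covered by the promotion that created the hub. For a hub created by a request, the amortized cost is at most zero.

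*Refilling a core.* Pair each removed unit, of leash $\ell>\gamma_y/3$, with an added unit, of leash $\ell'\le\gamma_y/6$. By (I1), the amortized cost of the pair is at most
$$-27\pi_i(\ell+48R_y)+28\pi_i(\ell'+48R_y)+\ell'\le\pi_i\gamma_y\Big(-9+4+\frac{29}6\Big)<0.$$

*The remaining members of an expiring hub.* They move by $\gamma_y$ to a hub of radius less than $\gamma_y/12$, so their weights grow by at most $5\gamma_y$. The amortized cost is at most $2m_i\cdot6\pi_i\gamma_y$.

Summing the last bound with Lemma 7 completes the proof. ∎

*Proof of Theorem 6.* The shadow distributions form a ledger with $E_t=0$. Let $\mu_t$ place at each hub twice the mass of its members. By (I3), this is a guide of size $2(L+2)h$. By Lemma 8, the shadows and the guide both have cost $2^{O(\sqrt{\log 2h})}C$. The configurations $G_t$ supplied by Theorem 3 now give properties 2 and 3. ∎

## 5 Trading the size of a guide for flow

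Theorem 3 needs more spare servers than the size of the guide. The next theorem shrinks the guide, so that the product of size and flow stays almost constant. Fix $Q\ge Q(h)$ and an integer $\beta\ge2Q$. For a ledger with a $\beta$-guide, write $T=F+\beta S$.

**Theorem 9.** *Consider a ledger with a $\beta$-guide of size $N\le\beta h$, and let $\eta\in(0,1]$ be such that $\eta N$ is an integer. One can construct online a second ledger, with a $\beta$-guide of size at most $Q(h)\lceil N/\beta\rceil$, such that $T^*\le520\,Q\beta\,T$.*

*If the second ledger is served with $s^*$ spare servers at cost $C^*$, then the first can be served with $s^*+\eta N$ spare servers at cost at most $C^*+2000\,Q\beta\,T/\eta$.*

Stars refer to the second ledger, which may take several steps for each step of the first.

### Step 1: A tree with small branches

Call the $N$ points of the guide $\mu_t$ *posts*. Label them $1,\dots,N$, move them along optimal matchings, and let $g_a$ be the position of post $a$.

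Apply Theorem 6 to a particle system of mass $\lceil N/\beta\rceil$ in which each post is an interval of length $1/\beta$ and the remaining particles stay at $o$. Requests will consist of $\beta$ whole posts, so each post has a single shadow $z_a$. The configurations $G^*$ given by that theorem form the new guide.

Let $K=10Q\beta$. We maintain a spanning tree on $\{0,1,\dots,N\}$ with root $0$, starting from the star centered at $0$.

- An edge $\{a,b\}$ between posts has *ends* $g_a,g_b$. Its *length* and its *weight* are both $d(g_a,g_b)$.
- An edge $\{a,0\}$ has ends $g_a,z_a$. Its length is $d(g_a,z_a)$, and its weight is $d(g_a,z_a)/K$.

A *branch* is the subtree of a child of the root. After the posts and their shadows have moved, we repeatedly apply the first applicable rule below.

- **(R1)** A non-tree edge $\{a,0\}$ closes a cycle that either contains an edge of more than twice its weight or has total weight zero. Insert it. In the first case delete a heaviest edge of the cycle, and in the second case delete the old parent edge of $a$.
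- **(R2)** A branch, with top vertex $c$, has at least $\beta$ posts. Choose a connected set $A\ni c$ of $\beta$ of them. Move their particles to $g_c$, issue a request for them, and move the particles back. The posts stay in place, but shadows may move.
- **(R3)** A non-tree edge between posts closes a cycle containing an edge of more than twice its weight. Insert it and delete a heaviest edge of the cycle.

Applications of (R1) and (R3) are called *swaps*.

**Lemma 10.** *The rules terminate in every time step. On termination, the tree path between any posts $a,b$ has length at most $8K\,d(g_a,g_b)$. Over the whole execution:*

1. *the shadows of the posts move by at most $2QS$ in total, and $S^*\le S$;*
2. *the ends of tree edges move by at most $2\beta S$ in total;*
3. *the cycles of all swaps have total length at most $16K\beta S$.*

*Proof.* Let $Z$ be the total distance moved by the shadows of posts. Let $\Gamma$ be the sum of $\sum_{a\in A}d(g_a,g_c)$ over all applications of (R2). The particle system has cost $(S+2\Gamma)/\beta$, so
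$$Z\le Q(S+2\Gamma),\qquad S^*\le Q(S+2\Gamma)/\beta.$$

When (R2) is applied, (R1) is not applicable. Hence each $a\in A\setminus\{c\}$ satisfies $d(g_a,z_a)>0$, and each edge on its path to $c$ has length at most $2d(g_a,z_a)/K$. It follows that $d(g_a,g_c)\le d(g_a,z_a)/(5Q)$. The request moves $z_a$ to $g_c$, so $z_a$ moves a positive distance of at least $4Q\,d(g_a,g_c)$. Thus $Z\ge4Q\Gamma$. Together with the upper bound on $Z$, this gives $\Gamma\le S/2$ and proves (1).

Within a time step, shadows lie in a fixed finite set. The bound on $Z$ therefore allows only finitely many applications of (R2). Between them, each swap either lowers the weight of the tree, or keeps it and raises the degree of the root. So the rules terminate.

On termination, every branch has fewer than $\beta$ posts. The path between $a$ and $b$ thus has at most $2\beta$ edges, of which at most two are at the root. Each has weight at most $2d(g_a,g_b)$, as (R3) is not applicable. The length of the path is at most $(2\beta+2K)\cdot2d(g_a,g_b)\le8K\,d(g_a,g_b)$.

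Posts move only when their degrees are at most $\beta$. The ends of edges therefore move by at most $\beta S+Z\le2\beta S$, which is (2).

This also bounds the total increase of the weight of the tree. A swap lowers that weight by at least half the weight of the deleted edge, so the deleted edges have total weight at most $4\beta S$. Only (R3) can enlarge a branch, and it is applied only when all branches have fewer than $\beta$ posts. Hence branches always have fewer than $2\beta$ posts, and every swap cycle has at most $2\beta$ edges. Its length is at most $2\beta+2K\le4K$ times the weight of the deleted edge. This proves (3). ∎

### Step 2: Passing fractional parts to the root

At the end of a time step, we divide $\nu_t(p)$ among the posts at $p$ into *accounts* $v_a\in[0,2\beta]$, of which at most one per point is not an integer. This is possible because $\nu_t\le2\beta\mu_t$.

The parent edge of each post $a$ carries a number $u_a$ with
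$$u_a\in[0,1+\eta),\qquad u_a\equiv\sum_{b\text{ in the subtree of }a}(v_b+\eta)\pmod 1.\tag{4}$$
The second ledger is
$$\nu^*=\sum_{a\text{ child of }0}u_a\,\delta_{z_a}.$$
Its mass is an integer by (4). At most $\beta G^*(p)$ posts have their shadow at $p$, so $\nu^*\le2\beta G^*$.

We maintain (4) through the following operations. Each operation is one step of the second ledger, and its exchange $E^*$ will be supported on shadows, hence on $\operatorname{supp}G^*$.

**Moves.** When posts or shadows move, all $v_a$ and $u_a$ stay unchanged and $E^*=0$. By Lemma 10, moves contribute at most $4QS$ to $F^*$.

**Swaps.** An edge outside the cycle keeps its orientation and the set of posts below it, so it keeps its value. The edges on the cycle get arbitrary values satisfying (4).

If the cycle avoids the root, then $\nu^*$ is unchanged. Otherwise the cycle has two root edges $\{a,0\}$ and $\{b,0\}$. Since $|\nu^*|$ remains an integer, $\nu^*$ changes by $\xi(\delta_{z_a}-\delta_{z_b})+E^*$, where $|\xi|\le2$ and $E^*$ is an integer multiple of $\delta_{z_b}$. The distance $d(z_a,z_b)$ is at most the length of the cycle. Swaps therefore contribute at most $32K\beta S$ to $F^*$.

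**Payments.** Once the rules have terminated, add $E_t(p)$ to the account of some post at $p$, for each $p$. This preserves (4). Then reach the new accounts by finitely many *payments* between posts, following an optimal transport. Accounts may be negative in between.

A payment of $f$ from $a$ to $b$ has *cost* $f\,d(g_a,g_b)$. The posts carried accounts of at most $2\beta$ when they moved, so all payments together cost at most $F+2\beta S$.

We execute a payment continuously. The values $u$ decrease on the path from $a$ to the lowest common ancestor of $a$ and $b$, and increase on the path from $b$ to that ancestor. A value that reaches $1+\eta$ is reset to $\eta$. A value that is about to drop below $0$ is reset to $1$. Between two resets of an edge, its value changes continuously by at least $\eta$ in total.

If the path avoids the root, then $\nu^*$ is unchanged. Otherwise let $a',b'$ be the children of the root above $a,b$. Then $\nu^*$ changes by $f(\delta_{z_{b'}}-\delta_{z_{a'}})+E^*$, where $E^*$ records the resets. By Lemma 10, $d(z_{a'},z_{b'})\le(8K+1)\,d(g_a,g_b)$. Payments therefore contribute at most $9K(F+2\beta S)$ to $F^*$.

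Adding the three contributions and using $S^*\le S$, we get
$$T^*=F^*+\beta S^*\le52KT=520\,Q\beta\,T.\tag{5}$$

### Step 3: Serving the first ledger

*Proof of Theorem 9.* At the end of a time step, post $a$ holds
$$y_a=v_a+\eta-u_a+\sum_{b\text{ child of }a}u_b$$
servers. By (4), this is an integer greater than $v_a-1$, so $y_a\ge\lfloor v_a\rfloor$. Let $Y^*$ be the current configuration serving the second ledger, and put
$$Y=Y^*+\sum_ay_a\delta_{g_a}.$$
By the choice of accounts, $Y\ge\lfloor\nu\rfloor$.

Let $p_a$ be the other end of the parent edge of $a$, and let $P=\sum_au_a(\delta_{p_a}-\delta_{g_a})$. Then
$$Y=Y^*-\nu^*+\nu+\eta\mu+P.$$
Comparing masses shows that $Y$ has $s^*+\eta N$ spare servers. When we take differences over a time step, the exchanges $E^*$ cancel between $Y^*$ and $\nu^*$. The cost of serving the first ledger is therefore at most
$$C^*+F^*+F+S+W,\tag{6}$$
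where $W$ is the sum of the norms of all changes of $P$.

To bound $W$, give each tree edge a credit equal to its length times $\min\{1,\tau/\eta\}$. Here $\tau$ is the total absolute continuous change of its value since its last reset. Initially, and after a swap whose cycle contains the edge, we set $\tau=\eta$. The total credit starts at zero. A reset changes $P$ by the length of the edge, and the credit pays for this exactly.

For the other operations, the change of $P$ plus the increase in credit is bounded using Lemma 10.

- Moves contribute at most $3$ times the movement of the ends, in total $6\beta S$.
- A swap contributes at most $5$ times the length of its cycle, in total $80K\beta S$.
- A payment of $f$ contributes at most $(1+1/\eta)f$ times the length of its path, in total $16K(F+2\beta S)/\eta$.

Hence $W\le118KT/\eta$. With (5), the bound (6) is at most $C^*+200KT/\eta$, as required. ∎

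## 6 The tradeoff on general metrics

*Proof of Theorem 2.* Choose an integer $Q=2^{O(\sqrt{\log h})}$ that is at least $Q(h)$, at least $16\log h$, and at least the factor $q$ of Theorem 3 for all sizes up to $Q(h)h$. Let
$$\lambda=\big\lceil2^{\log^{3/4}h}\big\rceil,\qquad\beta=2Q\lambda,\qquad s=\min\{k-h,\,h\}.$$
Note that $h/(s+1)\le k/(k-h+1)$. If $s<2Q\beta$, we run the work function algorithm with $h$ servers. Its ratio is less than $2h\le4Q\beta\cdot h/(s+1)$, which suffices. So assume $s\ge2Q\beta$.

Let $(x_t)$ be the fractional solution of the randomized algorithm, and let $C$ be its cost. Following optimal transports turns it online into a particle system of cost $C$, with a request at each $r_t$. Theorem 6 yields a ledger with $E_t=0$, mass $h$ and $\nu_t(r_t)\ge1$. It has a $\beta$-guide of size $N_0\le Q(h)h$, and $T_0\le2Q\beta C$. Serving this ledger with at most $s$ spare servers solves the $(h,k)$-server instance.

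Let $n_i=Qh/\lambda^i$, and let $m$ be minimal with $n_m\le s/(2Q)$. Then
$$1\le m\le1+\frac{\log(2Q^2h)}{\log\lambda}.$$
In particular, $m=O(\log^{1/4}h)$ and $m\le Q$. By minimality, $n_m>s/\beta$.

Apply Theorem 9 $m$ times. In application $i=0,\dots,m-1$, the current guide has size $N_i$, and we use
$$\eta_i=\min\Big\{1,\frac{\lfloor s/(2Q)\rfloor}{N_i}\Big\}.$$
All guides have size at most $Q(h)h$. Since $n_i\ge\beta$ for $i<m$, induction also gives $N_{i+1}\le Q\lceil n_i/\beta\rceil\le n_{i+1}$. We serve the last ledger by Theorem 3. The number of spare servers is at most
$$m\cdot\frac{s}{2Q}+Qn_m\le s.$$

Each application divides $n_i$ by $\lambda$ and multiplies $T_i$ by at most $1040Q^2\lambda$. Therefore
$$n_iT_i\le Qh\,(1040Q^2)^i\,T_0.$$
For $i<m$ we have $1/\eta_i\le4Qn_i/s$, so application $i$ adds at most $8000Q^2\beta\,n_iT_i/s$ to the cost. The last ledger is served at cost at most $QT_m\le Q\beta\,n_mT_m/s$. The total cost is at most
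$$\frac hs\cdot\beta^2\,Q^{O(m)}\cdot C=\frac hs\cdot2^{O(\log^{3/4}h)}\cdot C.$$
Finally, $h/s\le2k/(k-h+1)$, and $C$ is at most $\rho\cdot\mathrm{OPT}_h$ plus a constant. ∎

## 7 Conclusion

Up to a factor $h^{o(1)}$, no metric space is harder than the uniform one for the deterministic $(h,k)$-server problem, whatever the number of spare servers. By [BBCJ20], this factor cannot be replaced by a constant. Our proof does not decide whether it can be made polylogarithmic for all $k\ge h$.

Our algorithm needs to know $h$, and we make no claim about its running time. It would be interesting to achieve the same tradeoff for all $h\le k$ simultaneously, as LRU does for paging.
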